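# Optimal second-order regularity of planar ∞-harmonic functions and absolute minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ∞-harmonic function in a planar domain belongs to $W^{2,q}_{\rm loc}$ for all $q<3/2$, and that its Hessian is locally in weak $L^{3/2}$. This proves the Sobolev half of the optimal regularity conjecture in the plane. We also prove a uniform interior $C^{1,1/3}$ estimate and a weak $L^3$ estimate for $D|Du|^2$. All three estimates are optimal for Aronsson's example. They hold for absolute minimizers of every smooth Hamiltonian with positive definite Hessian and a minimum.

## 1. Introduction

Throughout, $H\in C^\infty(\mathbb R^2)$ satisfies $D^2H>0$ and $H(0)=\min H=0$. A locally Lipschitz function $u$ is an *absolute minimizer* for $H$ if it minimizes $\|H(Du)\|_{L^\infty(V)}$, for its own boundary values, on every compactly contained open set $V$. For $H(P)=|P|^2/2$ these are the ∞-harmonic functions.

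Aronsson's ∞-harmonic function $|z_1|^{4/3}-|z_2|^{4/3}$ led to the conjecture that the optimal regularity is
$$C^{1,1/3}_{\rm loc}\cap W^{2,q}_{\rm loc},\qquad 1\le q<3/2.$$
It is stated in this form by Fa, Miao and Zhou [FMZ, §1].

**Previous results.** For planar ∞-harmonic functions, Savin [S] proved $C^1$ regularity, and Evans and Savin [ES] proved $C^{1,\alpha}$ regularity for a small $\alpha$. Xu [X] recently proved $C^{1,1/3}_{\rm loc}$ regularity, with an estimate near nonconstant affine functions. Sobral, Teixeira and Urbano [STU] deduced uniform interior $C^{1,\beta}$ estimates for $\beta<1/3$. In higher dimensions, [O] gives $C^{1,\alpha}$ estimates with a non-explicit exponent. For general convex $H$ in the plane, $C^1$ regularity is due to Wang and Yu and to Fa, Wang and Zhou; see [FWZ].

At second order, Koch, Zhang and Zhou [KZZ] proved that $|Du|^\alpha\in W^{1,2}_{\rm loc}$ for $\alpha>0$, and that the distributional determinant $-\det D^2u$ is a nonnegative measure. This was extended to general $H$ in [FMZ]. These results do not control the derivative of the direction of $Du$. To my knowledge, it was not known that the Hessian of an arbitrary planar ∞-harmonic function is a function, or even a measure.

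**Theorem 1.** *For every $M>0$ there is $C=C(H,M)$ with the following property. Let $u$ be an absolute minimizer for $H$ in a disc $B_{2r}$, with $m:=\|Du\|_{L^\infty(B_{2r})}\le M$. Then $u\in C^{1,1/3}(B_r)\cap W^{2,q}(B_r)$ for all $1\le q<3/2$, and for all $\Lambda>0$,*
$$|\{z\in B_r:|D^2u|>\Lambda\}|\le Cr^2\Big(\frac{m}{r\Lambda}\Big)^{3/2},\tag{1.1}$$
$$[Du]_{C^{0,1/3}(B_r)}\le Cmr^{-1/3},\tag{1.2}$$
$$|\{z\in B_r:|D[H(Du)]|>\Lambda\}|\le Cr^2\Big(\frac{m^2}{r\Lambda}\Big)^{3}.\tag{1.3}$$

For ∞-harmonic functions, homogeneity makes $C$ an absolute constant. In Aronsson's example, $u_{11}$ is a multiple of $|z_1|^{-2/3}$ and $|\partial_1|Du|^2|$ is a multiple of $|z_1|^{-1/3}$. So none of the exponents can be improved, and neither weak space can be replaced by the corresponding Lebesgue space.

The main new result is (1.1). Estimate (1.2) reaches the endpoint not covered by [STU], and extends Xu's regularity theorem to general $H$ by a different proof. Estimate (1.3) raises the integrability of $D[H(Du)]$ from the exponent $2$ of [KZZ, FMZ] to the optimal one. We make no claim in higher dimensions.

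**Method.** We prove (1.2) by showing that the maps $z\mapsto z-DW(Du(z))$ are injective for approximate solutions $u$, whenever $W$ is a small solution of the hodograph equation. This is in the spirit of the comparison with Scherk's surface by Finn and Osserman [FO]. Katgi [K] uses a related two-point principle for the orthotropic $p$-Laplacian.

For (1.1) we use that level curves of $H(Du)$ consist of convex arcs joined at cusps, and that their support functions solve a heat equation. For ∞-harmonic functions, the link with the heat equation goes back to Aronsson (see [B]), and this structure was established by Xu [X] through inverse mean curvature flow. We derive what we need, for general $H$, directly from comparison with cones. The key new step is a quantitative continuation lemma (Lemma 5.1). It lets us sum the parabolic estimates over all level curves by Hardy's inequality, without counting the cusps.

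## 2. Preliminaries

Constants depend only on $H$ and $M$ unless stated otherwise. After changing $H$ outside a large disc, we may assume that $D^2H$ is bounded above and below by positive constants [FMZ, Appendix A]. Put
$$C_c(z)=\max\{P\cdot z:H(P)\le c\},\qquad A_\varepsilon=DH\otimes DH+\varepsilon D^2H.$$
Besides standard linear elliptic and parabolic theory, we use the following results. In (A)–(C), $u$ is as in Theorem 1.

**(A) Comparison with cones** [ACJS, Theorem 4.8]. If $u\le u(z_0)+C_c(\cdot-z_0)$ on the boundary of a compactly contained disc centred at $z_0$, then the same holds in the disc.

**(B) Approximation** [FMZ, Theorems 3.1, 3.2]. On each disc $B\Subset B_{2r}$ there are smooth solutions of $\operatorname{tr}(A_\varepsilon(Du^\varepsilon)D^2u^\varepsilon)=0$ that converge uniformly to $u$. For $V\Subset B$,
$$\limsup_{\varepsilon\to0}\|H(Du^\varepsilon)\|_{L^\infty(V)}\le\|H(Du)\|_{L^\infty(B)}.$$

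**(C) The $W^{1,2}$ estimate** [FMZ, §1.1]. The function $\mu=H(Du)^{1/2}$ satisfies $\|D\mu\|_{L^2(B_{3r/2})}\le Cm$. Also $D[H(Du)]\cdot DH(Du)=0$ a.e.

**(D) Quasiregular maps** [R, Chapter I]. A nonconstant smooth map $\Phi$ of a planar domain with $|D\Phi|^2\le K\det D\Phi$ is open and discrete, with positive local degree at every point.

**(E) Sturm's theorem** [A, C]. Let $Y$ be a nontrivial smooth solution of $Y_s=K(Y_{\vartheta\vartheta}+Y)$ on $S^1\times[s_0,\infty)$, where $K>0$ is smooth. For $s>s_0$, the function $Y(\cdot,s)$ has finitely many zeros, of finite orders $n_i$. The number of sign changes is nonincreasing on $[s_0,\infty)$, and across the time $s$ it drops by at least $\sum_i2\lfloor n_i/2\rfloor$.

We also need the usual increasing slope argument.

**Lemma 2.1.** *Let $u$ be a $C^1$ absolute minimizer near $\overline B_\delta(z_0)$. Let $h=H(Du)$, and suppose $h(z_0)>0$. Then some $z_1\in\partial B_\delta(z_0)$ satisfies*
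$$u(z_1)-u(z_0)\ge C_{h(z_0)}(z_1-z_0),\qquad h(z_1)\ge h(z_0).$$
*Consequently, the maximum of $h$ on any closed disc in the domain is attained on its boundary.*

*Proof.* Let $c\ge0$ be least such that $u\le u(z_0)+C_c(\cdot-z_0)$ on the circle. By (A) this holds in the disc, so $h(z_0)\le c$. Equality holds at some point $z_1$ of the circle. Differentiating along the radius gives $Du(z_1)\cdot(z_1-z_0)\ge C_c(z_1-z_0)$, so $h(z_1)\ge c$.

When this step is iterated, $u$ increases by a definite amount each time, so the chain leaves any given closed disc. Letting $\delta\to0$ gives the last assertion. ∎

## 3. The endpoint Hölder estimate

Fix $c_0>\max_{|P|\le M}H$ and let $\mathcal P=\{H\le c_0\}$.

**Proposition 3.1.** *There are functions $W_\lambda\in C^2(\mathcal P)$, smooth away from $0$ and linear in $\lambda\in\mathbb R^2$, with the following properties. For $|\lambda|=1$ and $\Psi_\lambda=DW_\lambda$:*

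1. *$D^2W_\lambda(DH^\perp,DH^\perp)=0$, and $|D^jW_\lambda(P)|\le C|P|^{4-j}$ for $j\le3$.*
2. *$|\Psi_\lambda(P)-\Psi_\lambda(P')|\ge C^{-1}|P-P'|^3$.*
3. *For each $P\neq0$ there is a unit vector $v$, independent of $\lambda$, with $|D\Psi_\lambda(P)v|\ge C^{-1}|P|^2$.*

For $H=|P|^2/2$ one can take $W_\lambda=|P|^4(\lambda_1\cos2\vartheta+\lambda_2\sin2\vartheta)$. These are the multiples of rotations of $P_1^4-P_2^4$, and the three properties are immediate.

*Proof.* By a linear change of variables, assume $D^2H(0)=I$. Let $\nu=(\cos\vartheta,\sin\vartheta)$, $\tau=\nu_\vartheta$ and $S(\vartheta,s)=C_{e^{-2s}/2}(\nu)$. The formula $P=S\nu+S_\vartheta\tau$ defines coordinates on $\mathbb R^2\setminus\{0\}$ in which $DH$ is parallel to $\nu$.

The function $\delta^{-2}H(\delta P)$ is smooth up to $\delta=0$. Hence, with all derivatives as $s\to\infty$,
$$e^sS=1+O(e^{-s}),\qquad K:=\frac{-S_s}{S+S_{\vartheta\vartheta}}=1+O(e^{-s}).$$
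Also $K>0$. Choose $s_0$ with $e^{-2s_0}/2>c_0$. For a solution of $Y_s=K(Y_{\vartheta\vartheta}+Y)$ on $s\ge s_0$, put $\Psi=Y\tau-Y_\vartheta\nu$ and $G=Y_s$. Then
$$\Psi_\vartheta=-(G/K)\nu,\qquad \Psi_s=G\tau-G_\vartheta\nu.\tag{3.1}$$
Since $P_\vartheta=(S+S_{\vartheta\vartheta})\tau$ and $P_s\cdot\nu=S_s$, we get $\Psi_\vartheta\cdot P_s=\Psi_s\cdot P_\vartheta$ and $\Psi_\vartheta\cdot P_\vartheta=0$. Thus $\Psi\cdot dP$ is closed, and its local primitives solve the equation in property 1.

*Step 1: choice of solutions.* Let $\mathcal V$ be the five-dimensional space of solutions whose data at $s_0$ are trigonometric polynomials of degree at most two. By (E), its nonzero elements have at most four sign changes at every time. By the maximum principle they are $O(e^s)$.

Suppose $Y=O(e^{\gamma s})$ with $\gamma\in\frac14+\frac12\mathbb Z$. Interior estimates give $Y_s-Y_{\vartheta\vartheta}-Y=O(e^{(\gamma-1)s})$. Fourier expansion and Duhamel's formula then give
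$$Y=\sum_{\gamma-1/2<1-j^2<\gamma}e^{(1-j^2)s}T_j(\vartheta)+O(e^{(\gamma-1/2)s}),$$
where $T_j$ is a combination of $\cos j\vartheta$ and $\sin j\vartheta$. Start at $\gamma=5/4$ and iterate. Requiring $T_0=0$ and then $T_1=0$ imposes three linear conditions. They define a subspace $\mathcal V_0$, of dimension at least two, on which
$$Y=e^{-3s}\big(T_2+O(e^{-s/4})\big)\quad\text{with all derivatives.}\tag{3.2}$$

We claim that $T_2\ne0$ if $Y\ne0$. Put $N=\int Y^2/K\,d\vartheta$ and $E=\int(Y_\vartheta^2-Y^2)\,d\vartheta$. Then
$$N'=-2E+O(e^{-s})N,\qquad E'=-2\int Y_s^2/K\le-2E^2/N.$$
So $(E/N)'\le Ce^{-s}|E/N|$. Therefore $E/N$ is bounded above, $N$ never vanishes, and the functions $Y(\cdot,s)/\|Y(\cdot,s)\|_2$ are precompact in $C(S^1)$.

Each limit has at most four sign changes, so it is not orthogonal to all trigonometric polynomials of degree at most two. Let $a(s)$ be the $L^2$ norm of the projection of $Y$ onto these polynomials. It follows that $\|Y\|_2\le C_Ya$ for large $s$. Projecting the equation and integrating by parts gives $a'\ge-(3+C_Ye^{-s})a$. Hence $\liminf e^{3s}a>0$, which proves the claim.

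We can therefore parametrize $\mathcal V_0$ by the coefficients $\lambda$ of $T_2$. Since $\Psi_\lambda\to0$ at the origin, $\Psi_\lambda\cdot dP$ has a single-valued primitive $W_\lambda$ with $W_\lambda(0)=0$. Property 1 follows from (3.2).

*Step 2: injectivity.* Let $\lambda\ne0$ and $b\in\mathbb R^2$. The function $Z=Y-b\cdot\tau$ belongs to $\mathcal V$. Away from the origin, $\Psi=b$ exactly at the multiple zeros of $Z$.

For large $s$, $Z$ has four sign changes if $b=0$, and two otherwise. By (E), it has no multiple zero in the first case. In the second case it has at most one, of order at most three. Thus $\Psi_\lambda$ is injective.

If $G=G_\vartheta=0$ at some point, take $b$ to be the value of $\Psi$ there. Since $Z_{\vartheta\vartheta}+Z=G/K$, this gives a zero of order at least four, which is impossible. Together with (3.2), this shows that on $\mathcal P\setminus\{0\}$,
$$C^{-1}|\lambda|\le e^{3s}|(G,G_\vartheta)|\le C|\lambda|.\tag{3.3}$$
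Property 3 follows from (3.1), with $v=P_s/|P_s|$.

*Step 3: property 2.* By (3.2), as $\delta\to0$ the maps $\delta^{-3}\Psi_\lambda(\delta P)$ converge to a nonzero multiple of a rotated copy of $(P_1^3,-P_2^3)$. This limit is injective. So compactness gives property 2 when $|P-P'|\ge\delta_0\max(|P|,|P'|)$, for any fixed $\delta_0>0$.

For the remaining pairs, write the coordinates as $(\vartheta,s)\pm\frac12(\alpha,\beta)$. Then $\varrho=|\alpha|+|\beta|^{1/2}$ is small and $|P-P'|\le Ce^{-s}\varrho$. Let $\Psi^1,\Psi^2$ be the members of the family with $(G,G_\vartheta)=(1,0)$ and $(0,1)$ at $(\vartheta,s)$. By (3.2) and (3.3), their derivatives in these coordinates are uniformly bounded nearby.

The increment of either map between the two points is $\alpha\Psi_\vartheta+\beta\Psi_s+\frac{\alpha^3}{24}\Psi_{\vartheta\vartheta\vartheta}+O(\varrho^4)$. By (3.1), in the basis $(\nu,\tau)$ the two increments are the columns of
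$$\begin{pmatrix}-\alpha/K+O(\varrho^3)&-\beta+O(\varrho^3)\\ \beta+O(\varrho^3)&-\alpha^3/(12K)+O(\varrho^4)\end{pmatrix}.$$
This matrix has norm $O(\varrho)$ and determinant $\beta^2+\alpha^4/(12K^2)+O(\varrho^5)$. For small $\delta_0$ its least singular value is at least $\varrho^3/C$. By (3.3), $|\Psi_\lambda(P)-\Psi_\lambda(P')|\ge e^{-3s}\varrho^3/C$ for $|\lambda|=1$, as required. ∎

**Lemma 3.2.** *Let $\mathcal L_\varepsilon W=\operatorname{tr}((\operatorname{cof}A_\varepsilon)D^2W)$. Let $W_\lambda^\varepsilon$ solve $\mathcal L_\varepsilon W_\lambda^\varepsilon=0$ in $\mathcal P$ with boundary values $W_\lambda$. Then $DW_\lambda^\varepsilon\to\Psi_\lambda$ locally uniformly in the interior of $\mathcal P$.*

*Proof.* Let $|\lambda|=1$ and $e=(W^\varepsilon_\lambda-W_\lambda)/\varepsilon$. By property 1, $|\mathcal L_\varepsilon e|\le C|P|^2$. Since $\mathcal L_\varepsilon|P|^2\ge2|DH|^2\ge|P|^2/C$, the maximum principle gives $|e|\le C$. We must show that $\varepsilon De(P_\varepsilon)\to0$ whenever $P_\varepsilon$ tends to an interior point $P_0$.

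Let $\nu,\tau$ be an orthonormal frame with $DH(P_\varepsilon)=|DH(P_\varepsilon)|\nu$. Put $R=\max(|P_\varepsilon|,\sqrt\varepsilon)$ and
$$\tilde e(\alpha,\beta)=e(P_\varepsilon+\sqrt\varepsilon\,\alpha\tau+\varepsilon R^{-1}\beta\nu).$$
In these variables, $\varepsilon R^{-2}\mathcal L_\varepsilon$ has diagonal coefficients $A_\varepsilon(\nu,\nu)/R^2$ and $A_\varepsilon(\tau,\tau)/\varepsilon$, and determinant $\det A_\varepsilon/(\varepsilon R^2)$. On bounded sets the first two are bounded above and the third is bounded below. So the operator is uniformly elliptic, and the right-hand side is $O(\varepsilon)$.

The interior $C^{1,\gamma}$ estimate in two dimensions now gives $\varepsilon|De(P_\varepsilon)|\le CR|D\tilde e(0)|\le CR$. This settles the case $P_0=0$.

If $P_0\neq0$, put $a=|DH(P_0)|$ and $b=D^2H(P_0)(\tau,\tau)$, using the limiting frame. A subsequence of $\tilde e$ converges in $C^1_{\rm loc}(\mathbb R^2)$ to a bounded function $\varphi$. In the variables $\alpha$ and $\sigma=a\beta/|P_0|+b\alpha^2/2$, the limiting equation is
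$$\varphi_{\alpha\alpha}+b\varphi_\sigma+b\varphi_{\sigma\sigma}=0.$$
Its symbol vanishes only at the origin, so $\varphi$ is constant. Hence $D\tilde e(0)\to0$. ∎

**Proof of (1.2).** By scaling take $r=1$, and assume $m>0$. Take $u^\varepsilon$ from (B) on $B_{7/4}$. For small $\varepsilon$, the set $Du^\varepsilon(\overline B_{3/2})$ lies in a fixed compact subset of the interior of $\mathcal P$. By Lemma 3.2, $|DW^\varepsilon_\lambda(Du^\varepsilon)|\le C_1m^3|\lambda|$ on $\overline B_{3/2}$. For $|\lambda|\le\lambda_0:=1/(8C_1m^3)$, consider
$$\Phi(z)=z-DW_\lambda^\varepsilon(Du^\varepsilon(z)).$$

Write $A=A_\varepsilon(Du^\varepsilon)$, $B=D^2W^\varepsilon_\lambda(Du^\varepsilon)$ and $N=D^2u^\varepsilon$. Then
$$A^{-1/2}D\Phi\,A^{1/2}=I-(A^{-1/2}BA^{-1/2})(A^{1/2}NA^{1/2}).$$
Both matrices in parentheses are symmetric and trace-free. So the right side is a scalar multiple of a rotation, and (D) applies to $\Phi$, with a constant depending on $\varepsilon$.

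Since $|\Phi-\mathrm{id}|\le1/8$, the degree of $\Phi$ on $B_{3/2}$ equals one at each point of $\Phi(B_1)$. By (D), $\Phi$ is injective on $B_1$.

Thus for $z\ne z'$ in $B_1$, the vector $z-z'$ is not in the image of the disc $|\lambda|\le\lambda_0$ under the linear map
$$\lambda\mapsto DW^\varepsilon_\lambda(Du^\varepsilon(z))-DW^\varepsilon_\lambda(Du^\varepsilon(z')).$$
The least singular value of this map is therefore at most $|z-z'|/\lambda_0$. Lemma 3.2 and property 2 give
$$|Du^\varepsilon(z)-Du^\varepsilon(z')|^3\le Cm^3|z-z'|+o(1)$$
uniformly on $B_1$. Hence $Du^\varepsilon\to Du$ uniformly there, and (1.2) follows. In the limit we also obtain
$$\min_{|\lambda|=1}|\Psi_\lambda(Du(z))-\Psi_\lambda(Du(z'))|\le Cm^3|z-z'|\qquad(z,z'\in B_1).\tag{3.4}$$
∎

In particular, absolute minimizers are $C^1$.

## 4. Level curves away from critical points

Write $z=(x,t)$. The *slope* of a curve means $dx/dt$. "Above" and "below" refer to $x$, and "forward" means increasing $t$.

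Put $L(\theta,c)=C_c(\theta,1)$, so that $L_c>0$ and $L_{\theta\theta}>0$. The point of $\{H=c\}$ with outer normal direction $(\theta,1)$ is
$$P(\theta,c)=(L_\theta,\,L-\theta L_\theta).$$
Put $k=L_c/L_{\theta\theta}$. This section and the next prove the following local estimate.

**Proposition 4.1.** *Let $u$ be an absolute minimizer near $[-10,10]\times[-2,2]$. Suppose that there $Du=P(\Theta,h)$, with $|\Theta|\le1/10$ and $1/2\le h\le2$. Then on $Q=(-1,1)^2$ the distribution $\Theta_x$ is a function, and*
$$|\{z\in Q:|\Theta_x|>\Lambda\}|\le C\Lambda^{-3/2}.$$
*The constant depends only on bounds for $k$, $1/k$ and finitely many derivatives of $k$ on $[-1,1]\times[\frac14,4]$.*

A *streamline* is a $C^1$ graph $x=\gamma(t)$ with $\dot\gamma=\Theta(\gamma,t)$. Streamlines are tangent wherever they meet.

For $P=P(\theta,c)$, the function $\phi(z)=u(z)-P\cdot z$ has two monotonicity properties.

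- **(M1)** Along a streamline on which $h\ge c$, its derivative is $L(\dot\gamma,h)-P\cdot(\dot\gamma,1)\ge0$. The inequality is strict where $\dot\gamma\ne\theta$.
- **(M2)** Along a line of slope $\theta$ on which $h\le c$, it is nonincreasing.

**Lemma 4.2.** *If $h=c$ on a streamline $\gamma$, and $h\le c$ in a one-sided neighbourhood below it, then $\gamma$ is convex. With "above" in place of "below", $\gamma$ is concave.*

*Proof.* If $\gamma$ is not convex, there are $t_0$ and $b>0$ with $\gamma(t)\le\ell(t)-b(t-t_0)^2$ near $t_0$, where $\ell$ is the tangent line at $t_0$. Lowering $\ell$ slightly gives a short chord below $\gamma$, of slope $\theta=\dot\gamma(t_0)$. By (M1), $\phi$ is strictly larger at the later endpoint of the chord. This contradicts (M2). The other case is symmetric. ∎

### Gaps

Through each point $z_0$ with $|x_0|\le8$ there is a streamline over $[-2,2]$ on which $h\ge h(z_0)$. To see this, iterate Lemma 2.1 with step $\delta$. By uniform continuity of $Du$ and strict convexity of $H$, each step is forward and has slope $\Theta+o(1)$. So a subsequence of the polygons converges to a forward streamline. For the backward part, use the absolute minimizer $-u(-z)$.

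Let $\mathcal A_c$ be the family of streamlines over $[-2,2]$ with $|\gamma(0)|\le9$ on which $h\ge c$. It is compact, and closed under pointwise minima and maxima. Let $X_c$ be the union of its graphs. Then $X_c=\bigcap_{c'<c}X_{c'}$, and $X_c$ coincides with $\{h\ge c\}$ where $|x|\le8$.

A *gap of level $c$* is a component of $(\mathbb R\times(-2,2))\setminus X_c$ that meets $\{|x|<7\}$. Any two gaps, of any levels, are nested or disjoint.

Given a point of a gap $U$, let $g_+$ be the lowest member of $\mathcal A_c$ above it and $g_-$ the highest member below it. We use $\pm\infty$ if there is none. Then
$$U=\{(x,t):t\in J,\ g_-(t)<x<g_+(t)\},$$
where $J=(a,b)$ is a component of $\{g_-<g_+\}\cap(-2,2)$. If the graph of $g_+$ lies in $\{|x|<8\}$, then over $J$ it satisfies $h=c$, and it is convex by Lemma 4.2. Likewise $g_-$ is concave.

Call $U$ *forward* if $g_+(a)=g_-(a)$. Then both graphs lie in $\{|x|<8\}$, and they are tangent at their common point, the *cusp*. The width $g_+-g_-$ is convex and increasing on $J$, so $b=2$. *Backward* gaps are defined symmetrically. All other gaps have $J=(-2,2)$ and positive width at both ends; we call them *through* gaps.

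Fix a point of $U$, and let $U_{c'}$ be the gap of level $c'$ containing it. This is defined for $c'\ge c$ and for $c'$ slightly below $c$. Since paths are compact,
$$U_c=\bigcup_{c'<c}U_{c'}.\tag{4.1}$$

A gap contained in a forward gap is forward, and so is an increasing union of forward gaps. A gap containing a forward gap is not backward. A gap containing a through gap is through.

Hence, if $U$ is forward, there is a finite $c_*\ge c$ such that $U_{c'}$ is forward for $c'\le c_*$ and through for $c'>c_*$. We call $U_*=U_{c_*}$ a *maximal* forward gap, and write $\theta_*$ for the slope at its cusp. Distinct maximal forward gaps are disjoint, so there are countably many. The same statements hold for backward gaps.

### Fronts

The *front* of a forward or backward gap is the union of its two boundary graphs over $\overline J$. For a through gap, each boundary graph that meets $\{|x|<7\}$ is a separate front.

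A front $\Sigma$ has both endpoints on $\{|t|=2\}$, and $x$ varies by at most $0.8$ on it. The slope is continuous and monotone along $\Sigma$, including through a cusp. Let $I$ be the compact interval of its values. Each $\theta\in I$ is attained at one point or on one segment. For such a point $z=(x,t)$, put
$$y(\theta)=x-\theta t,\qquad w(\theta)=P(\theta,c)\cdot z-u(z).$$
These do not depend on the choice of $z$. They are Lipschitz, and except at the countably many slopes of segments,
$$y_\theta=-t,\qquad w_\theta=P_\theta\cdot z=L_{\theta\theta}\,y.\tag{4.2}$$
The first identity is the usual one for Legendre transforms; in particular $|y_\theta|\le2$. The second holds because $\phi$ changes by $O(|\theta'-\theta|^2)$ along $\Sigma$ between the slopes $\theta$ and $\theta'$.

In a forward gap, convexity shows that the forward tangent ray from any point of the front stays in $\overline U$. If $\theta\in\operatorname{int}I$, its final position $y(\theta)+2\theta$ lies strictly between $g_-(2)$ and $g_+(2)$.

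Call a slope *regular* if it lies in $\operatorname{int}I$, except that for a maximal forward or backward gap we exclude its cusp slope.

**Lemma 4.3.** *Let $\Sigma$ be a front of a gap $U$ of level $c$. Suppose that $\Sigma$ meets $\{|x|<6\}$ and that $\theta_0$ is a regular slope. Then for $c'$ near $c$, the gaps $U_{c'}$ have fronts whose functions $y(\theta,c')$ form a smooth solution of*
$$y_c+k\,y_{\theta\theta}=0\tag{4.3}$$
*near $(\theta_0,c)$. When $U_{c'}$ is through, we use its upper or lower front according as $\theta_0$ occurs on the upper or lower graph of $\Sigma$.*

*Proof. Step 1: continuity.* Every interior slope other than a cusp slope is attained at some $t_0\in J$ near which the corresponding graph, say $g_+$, is not affine. We claim that $g_+^{c'}(t_0)\to g_+(t_0)$ as $c'\to c$.

From below this follows from (4.1). If it failed from above, a neighbourhood of $(g_+(t_0),t_0)$ would lie in every $U_{c'}$ with $c'>c$. Then $h\le c$ there, and $g_+$ would be affine near $t_0$ by Lemma 4.2. This proves the claim.

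Since $u\in C^1$, the slopes and the values of $y$ and $w$ at these points converge as well. The sets of slopes are intervals, and $y,w$ are uniformly Lipschitz in $\theta$. So $y,w$ are defined near $(\theta_0,c)$ and continuous at that point. The same argument applies at all nearby points.

*Step 2: the derivative in $c$.* Fix $\theta$ and let $c'\downarrow c$. Primes denote objects of level $c'$. Let $z\in\Sigma$ and $z'\in\Sigma'$ have slope $\theta$. Since $w'-w=\phi(z)-\phi'(z')$,
$$\phi(\zeta)\ge\phi(z),\quad \phi'(\zeta)\le\phi'(z')\quad\Longrightarrow\quad w'-w\le(P'-P)\cdot\zeta.\tag{4.4}$$
The same implication holds with all three inequalities reversed.

Suppose first that $\theta$ is not a cusp slope, and say $z$ lies on $g_+$. By Step 1, $z'$ lies on $g_+'$ over $J$. Let $\ell'$ be the tangent line at $z'$. The set $\{t\in J:\ell'\ge g_+\}$ is a compact interval containing the times of $z$ and $z'$. As $c'\downarrow c$, it shrinks to $\{t\in J:\dot g_+=\theta\}$. Over this interval, $\ell'$ lies in $\overline{U'}$.

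Let $\zeta_1,\zeta_2$ be the points of $\ell'$ over its first and last endpoints. Both lie on $g_+$. By (M1), (M2) and (4.4),
$$(P'-P)\cdot\zeta_1\le w'-w\le(P'-P)\cdot\zeta_2.$$
Thus $|w'-w|\le C(c'-c)$. Unless $\theta$ is the slope of a segment, the right derivative of $w$ in $c$ is $P_c\cdot z$.

Now let $z$ be the cusp, say of a forward gap. Then $c<c_*$, so we may assume $U'$ is forward too. By Step 1, the forward ray from $z'$ ends strictly between $g_-(2)$ and $g_+(2)$. Since $z'\notin U$, this ray meets $\Sigma$ at a point $\zeta$. By (M1) and (M2), $\zeta$ satisfies the hypotheses of (4.4).

For the reverse bound, let $\Gamma$ be the graph over $[-2,2]$ that follows $g_+\in\mathcal A_c$ up to the cusp, and then follows the tangent ray. On $\Gamma$ we have $\phi\le\phi(z)$.

Say $z'$ lies on $g'_+$. Follow its tangent line backward until it meets $g_-'$, at a time $t''$. Let $\Gamma'$ consist of this segment, the part of $g'_+$ after $z'$, and the part of $g'_-$ after $t''$. On $\Gamma'$ we have $\phi'\ge\phi'(z')$.

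The set $\Gamma'$ is the union of two graphs over $[t'',2]$. They agree at $t''$, and they lie on opposite sides of $\Gamma$ at $t=2$. So $\Gamma'$ meets $\Gamma$, and the reversed form of (4.4) applies at an intersection point. Again $|w'-w|\le C(c'-c)$.

*Step 3: the equation.* The continuous function $w$ has uniformly bounded right Dini derivatives in $c$, so it is Lipschitz. Almost everywhere,
$$w_c=P_c\cdot z=L_{\theta c}\,y-L_c\,y_\theta.$$
Equating mixed distributional derivatives with (4.2) gives (4.3). Smoothness follows from interior parabolic regularity. ∎

Let $\mathcal G$ be the set of points of $(-2,2)^2$ that lie on a front and have a regular slope. Near the corresponding $(\theta,c)$, the smooth map
$$Z(\theta,c)=(y-\theta y_\theta,\,-y_\theta)$$
satisfies $(\Theta,h)\circ Z=\mathrm{id}$. By invariance of domain it is a homeomorphism onto an open set. So $\mathcal G$ is open and is covered by countably many such charts.

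Put $F=y_c=kt_\theta$. Then $Z_\theta=t_\theta\,(\theta,1)$ and $Z_c=(F,0)-F_\theta\,(\theta,1)$. On $\mathcal G_1=\mathcal G\cap\{F\neq0\}$, the functions $\Theta$ and $h$ are smooth, and
$$|\det DZ|=\frac{F^2}{k}=kt_\theta^2,\qquad h_x=\frac1F,\qquad\Theta_x=\frac{kF_\theta}{F^2}.\tag{4.5}$$
Since $h_x\ne0$, each point of $\mathcal G_1$ lies on exactly one front.

### The remaining points

**Lemma 4.4.** *For a.e. $c$, no front of level $c$ contains a segment.*

*Proof.* Fix rationals $t_1<t_2$. Consider the straight streamlines over $[t_1,t_2]$ on which $Du$ is constant. Distinct ones are disjoint. So if two of them have midpoints at distance $\delta$, they stay within $2\delta$ of each other, and their slopes differ by $O(\delta)$.

Let their gradients be $P(\theta,c)$ and $P(\theta',c')$. On the first segment, $\phi$ is constant and $D\phi=0$. By uniform continuity of $Du$, $\phi$ varies by $o(\delta)$ on the second. Its derivative along the second is $L(\theta',c')-L(\theta',c)+O(\delta^2)$. Hence $|c'-c|=o(\delta)$ uniformly.

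Covering the midpoints by $O(1/\delta)$ intervals of length $\delta$ shows that the levels form a null set. Now take the union over $t_1,t_2$. ∎

Let $\mathcal E$ be the set of points of $Q$ joined to $\{t=2\}$ or to $\{t=-2\}$ by a straight streamline.

**Lemma 4.5.** *On each slice $(-1,1)\times\{t_0\}$ of $Q$, the function $\Theta$ takes only countably many values outside $\mathcal G\cup\mathcal E$.*

*Proof.* We begin with two observations about a point $z$ of the slice.

(i) Suppose $z$ lies on a front. If its slope is regular, then $z\in\mathcal G$. If its slope is an endpoint of $I$, then $z\in\mathcal E$. Otherwise its slope is one of the countably many cusp slopes of maximal gaps.

(ii) Suppose $z_n\to z$, where the $z_n$ lie in pairwise disjoint gaps. At most two of these gaps are unbounded. The open ends of the others on $\{t=\pm2\}$ are disjoint intervals in $[-10,10]$. So their widths at both ends of $J$ tend to zero. Their boundary graphs then lie in $\{|x|<7\}$, and by convexity their widths tend to zero uniformly. Each gap reaches $t=2$ or $t=-2$. A subsequence of the boundary graphs therefore converges to a streamline from $z$ to one of these lines that is both convex and concave. Thus $z\in\mathcal E$.

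Let $c=h(z)$. If $z$ is a limit of points of the slice with $h<c$, then (i) or (ii) applies. So assume that $z$ is a local minimum of $h$ on the slice. Discard the strict local minima and the endpoints of maximal nondegenerate intervals of constancy; both sets are countable.

If $h$ is not constant near $z$ in the slice, there is a monotone sequence $z_n\to z$ with $h(z_n)=c$, whose consecutive terms are separated by points with $h>c$. Choose $c_n>c$ smaller than $h$ at the two separating points next to $z_n$. The gaps of level $c_n$ containing $z_n$ meet the slice in disjoint intervals. Hence they are disjoint, and (ii) applies.

It remains to consider the countably many maximal open intervals $V$ of the slice on which $h$ is a constant $c$. For $c'>c$, let $U_{c'}$ be the gap containing $V$, and put $G_\pm=\lim_{c'\downarrow c}g^{c'}_\pm$. These are streamlines or are infinite. In the component of $\{G_-<x<G_+\}$ containing $V$, we have $h\le c$ where $|x|\le8$.

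By Lemma 4.2, a member of $\mathcal A_c$ through $z\in V$ is straight as long as it stays in this component. If $z\notin\mathcal E$, this segment is tangent to $G_+$ or $G_-$ at both ends. A graph that it touches is convex or concave, respectively, along the component. So it cannot touch the same graph at both ends.

Suppose two such lines both touch $G_+$ before $t_0$ and $G_-$ after $t_0$. By convexity, their difference vanishes at a time before $t_0$ and at a time after $t_0$. Hence they coincide. The same holds in the opposite order. So at most two points of $V$ lie outside $\mathcal E$. ∎

## 5. The local weak-type estimate

Equation (4.3) is parabolic in the direction of decreasing $c$. To estimate a front, we therefore need to continue it to higher levels by a definite amount.

**Lemma 5.1.** *There is $\eta>0$ with the following property. Let $\Sigma$ be a front meeting $Q$, of a gap $U$ of level $c$ that is not a maximal forward or backward gap. Suppose $[\theta_0-\rho,\theta_0+\rho]\subset I$ and $|t|\le3/2$ on this interval. Put*
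$$d=|\theta_0-\theta_*|+\sqrt{c_*-c}$$
*if $U$ has a cusp, and $d=\infty$ if $U$ is through. Let $\sigma=\min(\rho,d)$.*

1. *On $\Sigma$, we have $|\partial_\theta^jt|\le C_j\sigma^{-j}$ for $|\theta-\theta_0|\le\eta\sigma$ and $j\ge1$.*
2. *If $U$ is forward, then $g_+(2)-g_-(2)\ge\rho$. If also $d\le\eta\rho$, the tangent ray from the cusp of $U_*$ ends strictly between $g_-(2)$ and $g_+(2)$. The symmetric statement holds for backward gaps.*

*Proof.* By symmetry, suppose that $U$ is forward or that $\Sigma$ is the upper front of a through gap. Measure $x$ from the tangent line of slope $\theta_0$, and measure slopes from $\theta_0$. Then $\theta_0=0$ and $y(0,c)=0$. We use two estimates.

First, consider a front with $0\in I$. An endpoint has $|t|=2$ and a slope $\beta\in\partial I$, so its position satisfies
$$|x|=|y(\beta)+\beta t|\le|y(0)|+4|\beta|.\tag{5.1}$$

Second, suppose $y$ solves (4.3) between the levels $c_1$ and $c_2$, for all slopes within $\sqrt{c_2-c_1}$ of $\theta$. Test the equation with a bump function of that width and integral one. Since $|y_\theta|\le2$, we get
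$$|y(\theta,c_2)-y(\theta,c_1)|\le C\sqrt{c_2-c_1}.\tag{5.2}$$

*Continuation principle.* Let $0<\delta\le\rho$. Follow the fronts of $U_{c'}$ for $c_1<c'<c_2$, where these gaps are all forward, or all through with a fixed choice of side. Assume:

- as long as these fronts exist, both endpoints have $|x|\ge\delta$;
- just above $c_1$, we have $0\in\operatorname{int}I$ and $|y(0,c')|\le\delta/4$.

Then, for a fixed $\eta_0>0$, the function $y$ is a smooth solution on
$$|\theta|<\delta/8,\qquad c_1<c'<\min(c_2,\,c_1+\eta_0\delta^2).$$

Indeed, as long as $0\in I$ and $|y(0,c')|\le\delta/2$, estimate (5.1) gives $I\supset[-\delta/8,\delta/8]$. The fronts then meet $\{|x|<6\}$ in the original coordinates, so Lemma 4.3 applies. For small $\eta_0$, estimate (5.2) improves the bound to $|y(0,c')|\le3\delta/8$. By (4.1), this bound and the inclusion pass to an increasing limit of levels. Lemma 4.3 then continues the solution past that limit. This proves the principle.

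*Continuation up to $c_*$.* At level $c$ we have $|y(\pm\rho)|\le3\rho/2$. Use the tangent lines of slopes $\pm\rho$. For the upper front of a through gap they give $g_+(\pm2)\ge\rho/2$. For a forward gap they give
$$g_+(2)\ge\rho/2,\qquad g_-(2)\le-\rho/2.\tag{5.3}$$
These inequalities persist for larger gaps. The principle gives a solution on
$$|\theta|<\rho/16,\qquad c\le c'<\min(c_*,\,c+\eta_0\rho^2/4),$$
where $c_*=\infty$ for a through gap. If the solution reaches $c_*$, it is continuous up to that level by (4.1).

If $d\le\eta\rho$ with $\eta$ small, it does reach $c_*$. Then (5.2) gives $|y(\theta_*,c_*)+2\theta_*|\le C\eta\rho<\rho/2$. Together with (5.3), this proves assertion 2.

*Continuation past $c_*$.* Fix a small $\eta_1>0$. If $c_*-c\ge\eta_1\sigma^2$, we already have a solution on a box of width comparable to $\sigma$ and height comparable to $\sigma^2$.

Otherwise $|\theta_*|\ge\sigma/2$. Say $\theta_*<0$; the other case uses lower fronts. At level $c_*$, the slopes in $(-\sigma/16,\sigma/16)$ are then regular and occur on the upper graph. For small $\eta_1$, (5.2) gives
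$$|y(\theta,c_*)-y(\theta,c)|\le\sigma/1000\qquad(|\theta|\le\sigma/32).$$
By Lemma 4.3, $y$ continues smoothly across $c_*$ at these slopes, along the upper fronts of through gaps. These fronts are convex on all of $[-2,2]$. So for $c'$ just above $c_*$,
$$g_+^{c'}(\pm2)\ge y(\pm\sigma/32,c')+\sigma/16\ge\sigma/100.$$
This lower bound persists for larger $c'$. Apply the continuation principle with $c_1=c_*$ and $\delta=\sigma/100$.

In every case, for a fixed $\eta>0$, we obtain a solution on $|\theta|<2\eta\sigma$, $c\le c'<c+\eta\sigma^2$. It satisfies $|y|\le C\sigma$. Interior parabolic estimates at the final time $c'=c$ give assertion 1. ∎

The exponent $3/2$ comes from the next lemma, a variant of the estimates of Ghisi and Gobbino [GG] for roots of smooth functions.

**Lemma 5.2.** *If $\|f\|_{C^4([-1,1])}\le A$, then*
$$\int_{\{|f'|>\Lambda f^2\}}f^2\le C_A\Lambda^{-3/2}.$$

*Proof.* We may take $A=1$. For $j\ge0$, let $E_j$ be the part of the set of integration where $2^{-j-1}<|f'|\le2^{-j}$. On $E_j$ we have $|f|\le\epsilon_j:=(2^{-j}/\Lambda)^{1/2}$.

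Split $[-1,1]$ into at most $C2^{j/3}$ intervals of length at most $2^{-(j+1)/3}$. If $f'$ has three zeros in one of them, Rolle's theorem gives $|f'|\le2^{-j-1}$ there, so that interval misses $E_j$. Each other interval splits into at most three pieces on which $f$ is monotone. Each piece contributes at most
$$\Lambda^{-1}\int_{\{|f|\le\epsilon_j\}}|f'|\le2\epsilon_j/\Lambda.$$
The total is at most $C\Lambda^{-3/2}\sum_j2^{j/3-j/2}$. ∎

**Proof of Proposition 4.1.**

*Step 1: the set $\mathcal G_1$.* By Lemma 4.4, for a.e. $c$ no front of level $c$ contains a segment, and $c$ is not the level of a maximal gap. Fix such a $c$, and a front $\Sigma$ of level $c$ meeting $Q$. Then $t(\theta)$ is continuous on $I$ and smooth in its interior, and $|t|=2$ on $\partial I$.

Let $\rho(\theta)$ be the distance from $\theta$ to the complement of $\{\theta\in I:|t|<3/2\}$. Define $d(\theta)$ and $\sigma(\theta)$ as in Lemma 5.1. The function $\sigma$ is $1$-Lipschitz.

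Cover $\{|t|\le1\}$ by intervals centred at points $\theta_i$ of this set, of radius $\eta\sigma(\theta_i)$ and with overlap at most two. After decreasing $\eta$, Lemma 5.1 gives $|t|\le5/4$ on them. It also bounds the functions
$$s\mapsto\sigma(\theta_i)\,F\big(\theta_i+\eta\sigma(\theta_i)s\big)$$
in $C^4([-1,1])$. By Lemma 5.2 and (4.5), the integral of $|\det DZ|$ over the part of the $i$-th interval where $|\Theta_x|>\Lambda$ is at most $C\Lambda^{-3/2}/\sigma(\theta_i)$. Hence
$$\int_{\{|t|\le1,\ |\Theta_x|>\Lambda\}}|\det DZ|\,d\theta\le C\Lambda^{-3/2}\int_{\{|t|\le5/4\}}\big(\rho^{-2}+d^{-2}\mathbf 1_{\{d\le\eta\rho\}}\big)\,d\theta.\tag{5.4}$$
We now sum over the fronts and integrate in $c$.

For the first term, apply Hardy's inequality to $3/2-|t|$ on each component of $\{|t|<3/2\}$. This gives
$$\int_{\{|t|\le5/4\}}\rho^{-2}\,d\theta\le64\int_{\{|t|<3/2\}}t_\theta^2\,d\theta.$$
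By (4.5) and the area formula,
$$\int\sum_\Sigma\int_{\{|t|<3/2\}}kt_\theta^2\,d\theta\,dc\le|\mathcal G_1|\le16.$$

For the second term, fix a maximal forward gap $U_*$, and let $\omega_*$ be its width at $t=2$. By assertion 2 of Lemma 5.1, at each level at most one gap inside $U_*$ contributes. It contributes only if $\sqrt{c_*-c}\le\rho\le\omega_*$. The total contribution of $U_*$ is therefore at most
$$\int_0^{\omega_*^2}\int_{\mathbb R}\frac{d\theta\,ds}{(|\theta|+\sqrt s)^2}=4\omega_*.$$
Maximal forward gaps are disjoint, so $\sum\omega_*\le20$. Backward gaps are treated in the same way. The area formula and (5.4) now give
$$|\{z\in Q\cap\mathcal G_1:|\Theta_x|>\Lambda\}|\le C\Lambda^{-3/2}.\tag{5.5}$$

*Step 2: the set $\mathcal G\setminus\mathcal G_1$.* In a chart, the smooth map $(\theta,c)\mapsto(\theta,t)$ has Jacobian $-F_\theta$. This vanishes a.e. on $\{F=0\}$, so the image of $\{F=0\}$ is null. By Fubini's theorem, for a.e. $t$ the values of $\Theta$ on the slice of $\mathcal G\setminus\mathcal G_1$ at time $t$ form a null set.

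*Step 3: the set $\mathcal E$.* Let $\mathcal E_+$ be the set of points of $Q$ joined to $\{t=2\}$ by a straight streamline. Distinct lines of this kind do not meet for $1\le t\le2$. So their slope is a $2$-Lipschitz function $\beta(\xi)$ of their position $\xi\in[-2,2]$ at $t=3/2$. Extend $\beta$ to $[-2,2]$ with the same Lipschitz constant.

The map
$$(\xi,t)\mapsto\big(\xi+(t-\tfrac32)\beta(\xi),\,t\big)$$
carries a Borel set bijectively onto $\mathcal E_+$. Its Jacobian $j=1+(t-\frac32)\beta'(\xi)$ is nonzero a.e. Define $q_+=|\beta'/j|$ on $\mathcal E_+$, and $q_+=0$ elsewhere.

By the one-dimensional area formula, for a.e. $t$ and every interval $V$ of that slice,
$$|\Theta(V\cap\mathcal E_+)|\le\int_Vq_+\,dx.$$
Moreover,
$$|\{q_+>\Lambda\}|\le\int_{-2}^2\int_{\{|j|<|\beta'|/\Lambda\}}|j|\,dt\,d\xi\le\Lambda^{-2}\int_{-2}^2|\beta'|\,d\xi\le8\Lambda^{-2}.$$
Define $q_-$ in the same way for lines reaching $t=-2$.

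*Step 4: absolute continuity.* Put $q=|\Theta_x|\mathbf 1_{\mathcal G_1}+q_++q_-$. By Steps 1 and 3, $|\{z\in Q:q>\Lambda\}|\le C\Lambda^{-3/2}$. In particular $q\in L^1(Q)$.

Since $\Theta$ is continuous, Lemma 4.5 and Steps 2 and 3 give, for a.e. $t$ and all $-1<x_1<x_2<1$,
$$|\Theta(x_2,t)-\Theta(x_1,t)|\le\big|\Theta([x_1,x_2]\times\{t\})\big|\le\int_{x_1}^{x_2}q(x,t)\,dx.$$
So $\Theta$ is absolutely continuous on a.e. slice, and its distributional derivative satisfies $|\Theta_x|\le q$. ∎

## 6. Proof of Theorem 1

Take $r=1$. Estimate (1.2) was proved in Section 3. Recall that $\mu=H(Du)^{1/2}$ is comparable to $|Du|$.

**A local estimate.** For $z\in B_1$ with $\mu(z)>0$, let $R=R(z)$ be the largest radius at most $1/8$ such that $\mu\le2\mu(z)$ on $B_R(z)$. Applying (1.2) in this disc gives
$$|Du(\zeta)-Du(z)|\le C\mu(z)(|\zeta-z|/R)^{1/3}\quad\text{on }B_{R/2}(z).$$

Choose a rotation $O$ taking $(0,1)$ to the direction of $DH(Du(z))$. For a fixed small $\kappa>0$, put
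$$\tilde u(\zeta)=\frac{u(z+\kappa RO\zeta)}{\kappa R\,\mu(z)},\qquad\tilde H(P)=\frac{H(\mu(z)OP)}{\mu(z)^2}.$$
Then $\tilde u$ satisfies the hypotheses of Proposition 4.1 for $\tilde H$. The Hamiltonians $\tilde H$ are uniformly convex and bounded in $C^\infty_{\rm loc}$, so $\kappa$ and all constants are uniform.

By (C), applied in $B_R(z)$, the function $h=\tilde H(D\tilde u)$ is bounded in $W^{1,2}(Q)$. Since $D\tilde u=P(\Theta,h)$, Proposition 4.1 bounds $\tilde u_{xx}$ and $\tilde u_{xt}$ in weak $L^{3/2}(Q)$. Since $L_{\theta\theta}>0$, the derivative $\tilde u_t$ is a smooth function of $(\tilde u_x,h)$. So $\tilde u_{tt}$ obeys the same bound. Scaling back, $u\in W^{2,1}(B_{\kappa R}(z))$ and
$$|B_{\kappa R}(z)\cap\{|D^2u|>\Lambda\}|\le CR^2\Big(\frac{\mu(z)}{R\Lambda}\Big)^{3/2}.\tag{6.1}$$
Also $\mu\le\sqrt2\,\mu(z)$ on $B_{\kappa R}(z)$.

**Summation near critical points.** Suppose $R<1/8$. By Lemma 2.1, $\max_{\partial B_s(z)}\mu\ge2\mu(z)$ for $R\le s\le2R$. Put $v=(\mu-\sqrt2\,\mu(z))_+$. For a.e. such $s$,
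$$\frac{\mu(z)}2\le\frac1{2\pi s}\int_{\partial B_s(z)}v+\int_{\partial B_s(z)}|Dv|.$$
Integrate in $s$. Since $v=0$ on $B_{\kappa R}(z)$, Poincaré's inequality gives
$$R\,\mu(z)\le C\int_{B_{2R}(z)}|D\mu|.$$

Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|D\mu|\mathbf 1_{B_{3/2}}$. Including the case $R=1/8$, we obtain
$$\mu(z)/R\le C(m+\mathcal M)\quad\text{throughout }B_R(z).$$
By (C), $\|\mathcal M\|_{L^2}\le Cm$.

By Vitali's lemma, $B_1\cap\{Du\ne0\}$ is covered by discs $B_{\kappa R_i}(z_i)$ such that the discs $B_{\kappa R_i/5}(z_i)$ are disjoint. Summing (6.1) gives
$$|B_1\cap\{Du\neq0,\ |D^2u|>\Lambda\}|\le C\Lambda^{-3/2}\int_{B_2}(m+\mathcal M)^{3/2}\le C(m/\Lambda)^{3/2}.$$
In particular, $D^2u$ is integrable on $B_1\cap\{Du\ne0\}$.

For $i=1,2$, the function $(u_i-\epsilon)_+-(-u_i-\epsilon)_+$ vanishes near $\{Du=0\}$. It therefore belongs to $W^{1,1}(B_1)$, with gradient $\mathbf 1_{\{|u_i|>\epsilon\}}Du_i$. Letting $\epsilon\to0$ shows that $u\in W^{2,1}(B_1)$, with $D^2u=0$ a.e. on $\{Du=0\}$. This proves (1.1), and hence $u\in W^{2,q}(B_1)$ for all $q<3/2$.

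**Proof of (1.3).** At a.e. $z\in B_1$, the map $Du$ is approximately differentiable, with symmetric derivative $N=D^2u(z)$. Put $P=Du(z)$. By (3.4),
$$\min_{|\lambda|=1}|D\Psi_\lambda(P)N\xi|\le Cm^3|\xi|\qquad(\xi\in\mathbb R^2).$$
If $P\ne0$ and $N$ is invertible, take $\xi=N^{-1}v$, with $v$ from property 3 of Proposition 3.1. This gives
$$|P|^2|\det N|\le Cm^3|N|.$$
The same inequality is trivial in the remaining cases.

By (C), $N(DH(P),DH(P))=0$ a.e. For a symmetric $2\times2$ matrix this implies $|N\,DH(P)|^2=|DH(P)|^2|\det N|$. Therefore
$$|D[H(Du)]|^2\le Cm^3|D^2u|\quad\text{a.e. in }B_1.$$
Now (1.3) follows from (1.1). ∎

## References

[A] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988).

[ACJS] S. Armstrong, M. Crandall, V. Julin, C. Smart, *Convexity criteria and uniqueness of absolutely minimizing functions*, Arch. Ration. Mech. Anal. 200 (2011).

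[B] K. Brustad, *Infinity-harmonic functions in the plane: Regularity by injectivity*, arXiv:2606.08257.

[C] X.-Y. Chen, *A strong unique continuation theorem for parabolic equations*, Math. Ann. 311 (1998).

[ES] L. C. Evans, O. Savin, *$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions*, Calc. Var. Partial Differential Equations 32 (2008).

[FMZ] P. Fa, Q. Miao, Y. Zhou, *A quantative Sobolev regularity for absolute minimizers involving Hamiltonian $H(p)\in C^0(\mathbb R^2)$ in plane*, arXiv:1901.09539.

[FWZ] P. Fa, C. Wang, Y. Zhou, *Regularity of absolute minimizers for continuous convex Hamiltonians*, arXiv:1901.02379.

[FO] R. Finn, R. Osserman, *On the Gauss curvature of non-parametric minimal surfaces*, J. Analyse Math. 12 (1964).

[GG] M. Ghisi, M. Gobbino, *Higher order Glaeser inequalities and optimal regularity of roots of real functions*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 12 (2013).

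[K] Y. Katgi, *Sharp gradient regularity for planar orthotropic $p$-harmonic functions*, arXiv:2612.15237.

[KZZ] H. Koch, Y. R.-Y. Zhang, Y. Zhou, *An asymptotic sharp Sobolev regularity for planar infinity harmonic functions*, J. Math. Pures Appl. 132 (2019); arXiv:1806.01982.

[O] OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*, preprint, 2026, github.com/openai/math.

[R] S. Rickman, *Quasiregular Mappings*, Springer, 1993.

[S] O. Savin, *$C^1$ regularity for infinity harmonic functions in two dimensions*, Arch. Ration. Mech. Anal. 176 (2005).

[STU] A. Sobral, E. Teixeira, J. M. Urbano, *Qualitative-to-quantitative regularity for degenerate equations*, arXiv:2610.13137.

[X] K. Xu, *Infinity-harmonic functions and inverse mean curvature flow clusters*, arXiv:2607.06698.
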